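\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
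\newcommand{\Nbd}[2]{\mathcal N_{#1}(#2)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[A power saving in Vitushkin's inequality]{A Power Saving in Vitushkin's Inequality\\for Arbitrary Compact Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The open half of Vitushkin's conjecture predicts that Favard length is bounded by a constant multiple of analytic capacity. We prove that there is an absolute constant $c>0$ such that
\[
 \Fav(\Nbd{\delta}{K})\lesssim(\log\delta^{-1})^{1/2-c}\,\gamma(\Nbd{\delta}{K})
\]
for every compact subset $K$ of the unit disk and every $\delta\in(0,1/2)$. Nothing is assumed about the length, regularity or structure of $K$. The exponent $1/2$ is classical, and it is optimal if Favard length is replaced by the length of a single projection. We deduce a bound for the Favard length of level sets of Cauchy transforms of point masses which is smaller than the sharp Anderson--Eiderman bound for their Hausdorff content. The proof treats the Cauchy transform of a sheared measure as a holomorphic function of a complex shear parameter, and follows this function along Brownian motion. The conjecture itself, which corresponds to exponent zero, remains open.
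\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:introduction}
Write $\pi_\theta(p):=\re(e^{-i\theta}p)$ for $p\in\C$, and $|A|$ for the Lebesgue measure of $A\subset\R$. A compact set $K\subset\C$ has \emph{Favard length}
\[
 \Fav(K):=\frac1\pi\int_0^\pi|\pi_\theta(K)|\,d\theta .
\]
Its \emph{analytic capacity} $\gamma(K)$ is the supremum of $\lim_{p\to\infty}|pf(p)|$ over the holomorphic functions $f$ on $\C\setminus K$ with $|f|\le1$ and $f(\infty)=0$. We denote the closed $\delta$-neighbourhood of $K$ by $\Nbd{\delta}{K}$.

What remains of Vitushkin's conjecture is the implication
\begin{equation}\label{eq:qualitative}
 \Fav(K)>0\quad\Longrightarrow\quad\gamma(K)>0,
\end{equation}
together with its quantitative form
\begin{equation}\label{eq:quantitative}
 \Fav(K)\lesssim\gamma(K);
\end{equation}
see \cite{CT,Dab}. We show in Proposition~\ref{prop:equivalence} that these two statements are equivalent. By outer regularity, it would suffice to prove \eqref{eq:quantitative} for $\delta$-neighbourhoods.

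For $K$ in the unit disk and $\delta\in(0,1/2)$, Frostman's lemma and Melnikov's curvature estimate \cite{Mel} give
\begin{equation}\label{eq:classical}
 \sup_\theta|\pi_\theta(\Nbd{\delta}{K})|
 \lesssim(\log\delta^{-1})^{1/2}\,\gamma(\Nbd{\delta}{K}).
\end{equation}
This cannot be improved. The four-corner Cantor set has a projection of positive length, while its neighbourhoods have capacity comparable to $(\log\delta^{-1})^{-1/2}$ \cite{MTV}. The conjecture says that averaging over $\theta$ removes the logarithm. As far as we know, averaging had not been shown to gain anything for general sets. In this article we show that it gains a power.

\subsection{A power saving for every compact set}

\begin{theorem}\label{thm:main}
There are absolute constants $c\in(0,1/2)$ and $C$ with the following property. If $K\subset\C$ is compact, $\delta>0$ and $E=\Nbd{\delta}{K}$, then
\begin{equation}\label{eq:main}
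 \Fav(E)\le C\left[\log\left(2+\frac{\Fav(E)}{\delta}\right)\right]^{1/2-c}\gamma(E).
\end{equation}
\end{theorem}

In particular, $\Fav(K)=0$ whenever $\gamma(\Nbd{\delta}{K})=o\bigl((\log\delta^{-1})^{c-1/2}\bigr)$ along a sequence $\delta\to0$. The set $K$ may have non-$\sigma$-finite length, and it may be flat or two-dimensional over arbitrary ranges of scales. The next form of the theorem does not refer to a scale.

\begin{corollary}\label{cor:disks}
If $E$ is a union of $n$ closed disks of arbitrary radii, then
\[
 \Fav(E)\lesssim(\log2n)^{1/2-c}\,\gamma(E).
\]
\end{corollary}

\subsection{Level sets and Cantor sets}
Let $P$ be a polynomial of degree $n$. Anderson and Eiderman \cite{AE} proved that $\{|P'/P|\ge\lambda\}$ has one-dimensional Hausdorff content $O(\lambda^{-1}n\sqrt{\log2n})$, and that this order is attained. The average projection is always smaller.

\begin{corollary}\label{cor:level}
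For $p_1,\dots,p_n,a_1,\dots,a_n\in\C$ and $\lambda>0$,
\[
 \Fav\biggl(\biggl\{p:\biggl|\sum_{j=1}^n\frac{a_j}{p-p_j}\biggr|\ge\lambda\biggr\}\biggr)
 \lesssim\frac{(\log2n)^{1/2-c}}{\lambda}\sum_{j=1}^n|a_j|.
\]
\end{corollary}

Theorem~\ref{thm:main} also turns capacity computations into projection theorems. Chang, D\k{a}browski and Del Nin \cite{CDD} study Cantor sets whose $n$th generation $K_n$ consists of $4^n$ disks of radius $r_n$, where $r_{n+1}\le r_n/3$ and each group of four children may be rotated freely. With $\theta_k=4^{-k}/r_k$, they prove $\gamma(K_n)\asymp(\sum_{k\le n}\theta_k^2)^{-1/2}$. Corollary~\ref{cor:disks} therefore gives
\[
 \Fav(K_n)\lesssim(n+1)^{1/2-c}\Bigl(\sum_{k\le n}\theta_k^2\Bigr)^{-1/2}
\]
for every choice of rotations. If $\theta_k\asymp(k+1)^{-a}$ with $0<a<c$, the limit set has infinite length and zero Favard length.

Similarly, let $K$ be the noncollinear attractor of $m$ similarities of ratio $1/m$ satisfying the disk separation assumptions of Jia, Mangiapanello, Marshall and Risner \cite{JMMR}. They prove that $\gamma(\Nbd{\delta}{K})\asymp_K(\log\delta^{-1})^{-1/2}$ \cite[Theorem~6.1]{JMMR}. Hence, for small $\delta$,
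\[
 \Fav(\Nbd{\delta}{K})\lesssim_K\gamma(\Nbd{\delta}{K})^{1+2c},
\]
with no condition on the rotations.

\subsection{Related work}
\subsubsection{Analytic capacity and projections}
Vitushkin conjectured that $\gamma$ and $\Fav$ vanish on the same sets. For sets of finite length this follows from theorems of Besicovitch, Calder\'on and David; see \cite{Dav}. Mattila \cite{Mat} showed that it fails in general, and Jones and Murai \cite{JM} disproved the converse of \eqref{eq:qualitative}.

Earlier progress on \eqref{eq:quantitative} requires more than large Favard length. Chang and Tolsa \cite{CT} bound $\gamma(K)$ from below when a single measure on $K$ has square-integrable projections over an interval of directions. D\k{a}browski and Villa \cite{DV} treat sets with plenty of big projections at all locations and scales. D\k{a}browski \cite{Dab} proves that $\Fav(K)\gtrsim\diam K$ implies $\gamma(K)\gtrsim\diam K$ when $K$ is Ahlfors regular, and also when the hypothesis holds at all locations and scales. His rectangles adapted to an interval of directions are the real-variable counterpart of the complex shears used here.

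\subsubsection{Decay of Favard length}
Nazarov, Peres and Volberg \cite{NPV} proved a power law for the four-corner set, and Bond and Volberg \cite{BV} obtained a weaker rate for general homogeneous self-similar sets without rotations. The paper \cite{JMMR}, which prompted this work, constructs particular self-similar sets satisfying $\Fav\lesssim\gamma^s$ along their neighbourhoods for any prescribed $s\in(1,2)$. Sharp rates for random rotations are found in \cite{CDD}. For the sets of \cite{NPV,JMMR,CDD}, the exponents obtained there are better than ours.

\subsubsection{Sources of the method}
Our starting point is the symmetrization identity of Melnikov \cite{Mel}. Positive symmetrizations of other kernels were found by Chousionis, Mateu, Prat and Tolsa \cite{CMPT}. The inequality in Proposition~\ref{prop:positivity} says that a certain curve in Hilbert space always moves away from its past, up to an error. Our use of it was suggested by the fact that such curves in the plane cannot wind without expanding; see Manselli and Pucci \cite{MP}. The choice of scales by an entropy increment in Section~\ref{sec:blocks} is a standard device; compare \cite{Hoc}.

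\subsection{Notation and organization}
From now on, constants in $\lesssim$ and $\asymp$ are absolute unless a subscript says otherwise. The total variation of a measure is $\|\nu\|$, and $B(p,r)$ is a closed disk. For $p=(x,y)\in\R^2\cong\C$ and $z\in\C$, put
\[
 P_z(p):=y+zx .
\]
For real $t$, the map $P_t$ is a multiple of an orthogonal projection. We write $P_t\nu\le A$ if the image of $\nu$ has a density bounded by $A$. For $z$ in the upper half-plane $\HH$, the map $P_z$ is an invertible linear map of the plane. Points of $\HH$ are written $z=t+ih$, and $d$ is the distance of the hyperbolic metric $|dz|/h$.

Section~\ref{sec:shears} studies the curvature of $P_z\nu$ as a function of $z$. Section~\ref{sec:brownian} deduces that this function is unlikely to decay quickly along a Brownian path. Section~\ref{sec:measures} observes that it must decay quickly above each $t$ with $P_t\nu\lesssim1$, and so bounds the curvature of a measure with many bounded projections. Favard length supplies a different measure in each direction, and Section~\ref{sec:blocks} shows that these measures are nearly proportional on most blocks of scales. Section~\ref{sec:conclusions} completes the proofs and describes what is left open.

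\section{Curvature under complex shears}\label{sec:shears}
\subsection{Curvature and capacity}
Let $c(p,q,r)$ be the reciprocal of the circumradius of three points, and let $c^2(\nu):=\iiint c^2\,d\nu\,d\nu\,d\nu$. We use the following theorem of Melnikov \cite{Mel}. Tolsa \cite{Tol03} showed that it characterizes analytic capacity.

\begin{theorem}\label{thm:Melnikov}
Let $\nu$ be a positive measure on a compact set $E$. If $\nu(B(p,r))\le r$ for all disks and $c^2(\nu)\le\|\nu\|$, then $\gamma(E)\gtrsim\|\nu\|$.
\end{theorem}

A triple of diameter $\rho$ has curvature at most $2/\rho$. Thus, for every $p$ and $\rho>0$,
\begin{equation}\label{eq:one-scale}
 \iint_{\rho/2<\diam\{p,q,r\}\le\rho}c(p,q,r)^2\,d\nu(q)\,d\nu(r)
 \lesssim\left(\frac{\nu(B(p,\rho))}{\rho}\right)^2 .
\end{equation}

\subsection{A holomorphic family of Cauchy transforms}
In the rest of this section, $\nu\ne0$ is a positive measure with a bounded, compactly supported density. Define
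\begin{equation}\label{eq:f}
 f(z)(p):=\int\frac{d\nu(q)}{P_z(p-q)},\qquad z\in\C\setminus\R .
\end{equation}
This is a holomorphic function with values in $L^2(\nu)$, and $f(\bar z)=\overline{f(z)}$. Throughout the paper, $\ip{\cdot}{\cdot}$ is the \emph{complex bilinear} extension of the real inner product. Put
\[
 u(z):=\im f(z),\qquad U(z):=\|f(z)\|^2 .
\]

For a triple $p,q,r$, write $e_1=p-q$, $e_2=q-r$, $e_3=r-p$ and $e_j=(x_j,y_j)$, with indices modulo three. If $K_1,K_2$ are odd kernels of size $O(1/|e|)$, averaging over the six orderings of the triple gives
\begin{equation}\label{eq:symmetrization}
 \ip{K_1*\nu}{K_2*\nu}=-\frac16\iiint\sum_{j\ne l}K_1(e_j)K_2(e_l)\,d\nu\,d\nu\,d\nu .
\end{equation}
The integrals converge absolutely. The image of the triple under $P_z$ has curvature
\begin{equation}\label{eq:cz}
 c_z=\frac{2h\,|\det(e_1,e_2)|}{|P_z(e_1)P_z(e_2)P_z(e_3)|}.
\end{equation}

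\begin{lemma}\label{lem:basic}
For $z=t+ih$ and $z'$ in $\HH$, and $a\ge h$,
\begin{gather}
 \ip{f(z)}{f(z)}=0,\qquad U(z)=\frac16\iiint c_z^2\,d\nu\,d\nu\,d\nu,\label{eq:isotropy}\\
 U(z')\le e^{8d(z,z')}U(z),\qquad U(t+ia)\le(a/h)^{5/3}U(z).\label{eq:harnack}
\end{gather}
\end{lemma}
\begin{proof}
The numbers $w_j=P_z(e_j)$ sum to zero. Hence $\sum_{j\ne l}1/(w_jw_l)=0$, while $-\sum_{j\ne l}1/(w_j\bar w_l)=c_z^2$ is Melnikov's identity. So \eqref{eq:isotropy} follows from \eqref{eq:symmetrization}.

Put $s_j=hx_j/w_j$, so that $|s_j|\le1$. By \eqref{eq:cz}, $h|\nabla\log c_z^2|\le8$, which gives the first inequality in \eqref{eq:harnack}.

Let $\E_z$ denote the average over triples with respect to the probability measure proportional to $c_z^2\,d\nu\,d\nu\,d\nu$. Differentiating under the integral, we find
\[
 h\,\partial_h\log U=2-2\,\E_z\sum_j|s_j|^2,\qquad
 h^2\partial\bar\partial\log\frac{U}{h^2}
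 =\E_z\Bigl|\sum_js_j\Bigr|^2-\Bigl|\E_z\sum_js_j\Bigr|^2 .
\]
Since $f$ is holomorphic, $\log U$ is subharmonic, so the left side of the second identity is at least $1/2$. Therefore $\E_z\sum|s_j|^2\ge1/6$ and $h\,\partial_h\log U\le5/3$.
\end{proof}

What matters below is that $5/3<2$.

\subsection{Correlation with the past}
The next inequality is the main geometric input.

\begin{proposition}\label{prop:positivity}
There is an absolute constant $C_0\ge1$ such that, for $z=t+ih\in\HH$ and every $b\ge h$,
\[
 \int_h^b\ip{u(z)}{u(t+ia)}\,\frac{da}a\ge-C_0U(z).
\]
\end{proposition}
\begin{proof}
After the change of variables $(x,y)\mapsto(hx,y+tx)$, we may take $z=i$. By \eqref{eq:harnack}, the range $a\le2$ contributes $O(U(i))$. So assume $b>2$ and put $g=\int_2^bu(ia)\,da/a$.

For a vector $e=(x,y)$, write $k=x/y$, so that $P_\zeta(e)=y(1+\zeta k)$. Set
\[
 Y(k):=\arctan(bk)-\arctan(2k)
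 =-\int_2^b\frac1{2i}\left(\frac1{1+iak}-\frac1{1-iak}\right)\frac{da}a .
\]
Then $g$ is the convolution of $\nu$ with $-Y(k)/y$. Let $\tilde g$ be the convolution of $\nu$ with $-Y(k)/P_i(e)$. The identity
\[
 \frac1{(1\pm iak)(1+ik)}=\frac1{1\pm iak}
 +\frac1{\pm a-1}\left(\frac1{1\pm iak}-\frac1{1+ik}\right)
\]
and \eqref{eq:harnack} give
\[
 \|\tilde g-g\|\lesssim\int_2^b\bigl(\|f(ia)\|+\|f(i)\|\bigr)\frac{da}{a^2}\lesssim U(i)^{1/2}.
\]
Since $\ip{u(i)}{g}=\im\ip{f(i)}{g}$, it suffices to show that $\im\ip{f(i)}{\tilde g}\ge-CU(i)$.

We apply \eqref{eq:symmetrization}. For almost every triple, the slopes $k_j=x_j/y_j$ are finite and distinct. Since $\sum y_j=\sum y_jk_j=0$, there is $\lambda\ne0$ with $y_j=\lambda(k_{j+1}-k_{j+2})$. With $w_j=y_j(1+ik_j)$, the symmetrized kernel is
\[
 \sum_{j\ne l}\frac{Y(k_l)}{w_jw_l}=-\sum_j\frac{Y(k_j)}{w_{j+1}w_{j+2}} .
\]
Put $\tau(k)=k^2/(1+k^2)$. We have
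\[
 \im\frac1{(1+ik)(1+ik')}=-\frac{\tau(k)-\tau(k')}{k-k'},
\]
so the imaginary part of the symmetrized kernel equals
\begin{equation}\label{eq:area}
 \mathcal A(Y):=\frac{\sum_jY(k_j)\bigl(\tau(k_{j+1})-\tau(k_{j+2})\bigr)}
 {\lambda^2(k_1-k_2)(k_2-k_3)(k_3-k_1)} .
\end{equation}
The numerator is twice the signed area of the triangle with vertices $(Y(k_j),\tau(k_j))$. The quotient is symmetric in the three slopes, and the denominator is positive when $k_1<k_2<k_3$. Hence $\mathcal A(Y)\ge0$ for any function $Y$ such that $k\mapsto(Y(k),\tau(k))$ runs counterclockwise around a convex curve.

For $Y_0(k)=k/(1+k^2)$, this curve is a circle of diameter one, and
\[
 \mathcal A(Y_0)=\lambda^{-2}\prod_j(1+k_j^2)^{-1}=\tfrac14c_i^2 .
\]
For $k>0$, regard all functions of $k$ as functions of $\tau\in(0,1)$. Then $Y_0=\sqrt{\tau(1-\tau)}$, $Y_0''=-\frac14Y_0^{-3}$, and
\[
 \frac{d}{d\tau}\arctan(bk)=\frac{\psi_b(\tau)}{2Y_0},\qquad
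 \psi_b(\tau):=\frac b{1+(b^2-1)\tau}.
\]
The function $\psi_b$ is decreasing, and $\psi_b\le1$ on $[1/2,1]$. So the second derivative of $\arctan(bk)$ is at most $\frac14Y_0^{-3}$. That of $\arctan(2k)$ is $O(Y_0^{-3})$. Consequently $Y+CY_0$ is concave in $\tau$ for an absolute constant $C$.

This function vanishes at $\tau=0$ and $\tau=1$, and it is odd in $k$. It therefore defines a convex curve, traversed counterclockwise. Thus $\mathcal A(Y)\ge-Cc_i^2/4$, and \eqref{eq:isotropy} finishes the proof.
\end{proof}

\section{A harmonic measure estimate}\label{sec:brownian}
We now keep only the properties found in Section~\ref{sec:shears}, in a form that is stable under small errors. Let $F$ be a nowhere vanishing holomorphic function on $\HH$ with values in the complexification of a real Hilbert space. Put $u=\im F$ and $U=\|F\|^2$. Fix a height $B$. For $z=t+ih$ and $h\le b\le B$, define
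\begin{gather*}
 g_b(z):=\int_h^bu(t+ia)\,\frac{da}a,\qquad H_b(z):=\ip{F(z)}{g_b(z)},\\
 J(z):=\int_h^BU(t+ia)^{1/2}\,\frac{da}a .
\end{gather*}

\begin{definition}\label{def:admissible}
Let $\Omega$ be a relatively compact open subset of $\HH$ containing $i$. We call $(F,\Omega,B)$ \emph{$R$-admissible} if $B\ge e^R\sup_\Omega\im z$ and the following conditions hold for every $z=t+ih\in\overline\Omega$. Here $\zeta,\zeta'$ range over the points within hyperbolic distance $R$ of the segment $[z,t+iB]$.
\begin{enumerate}[(i)]
 \item $|\ip{F(\zeta)}{F(\zeta)}|\le U(\zeta)/R$.
 \item $U(\zeta')\le2e^{8d(\zeta,\zeta')}U(\zeta)$.
 \item $U(t+ia)\le2(a/h)^{5/3}U(z)$ for $h\le a\le B$.
 \item $\im H_b(z)\ge-2C_0U(z)$ for $h\le b\le B$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:harmonic}
There are absolute constants $R$ and $\kappa,\beta\in(0,1)$ such that, for every $R$-admissible triple and every $D\ge1$, the set
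\[
 \bigl\{z\in\partial\Omega:\ U(z)^{1/2}J(z)^{1-\kappa}\le D^{-1}U(i)J(i)^{-\kappa}\bigr\}
\]
has harmonic measure $O(D^{-\beta})$ in $\Omega$ at the point $i$.
\end{theorem}

Let $z_s$ be the diffusion in $\HH$ with generator $\cL:=h^2\Delta$, and let $T_\Omega$ be its exit time from $\Omega$. It is a time change of Brownian motion, so its exit distribution is harmonic measure. Also $\E T_\Omega<\infty$. For a large constant $M$, put
\begin{equation}\label{eq:Z}
 Z(z):=\max\Bigl\{MU(z),\ \max_{h\le b\le B}|H_b(z)|\Bigr\}.
\end{equation}
We show that $\log Z$ has a strictly positive drift, in steps of bounded size.

\begin{proposition}\label{prop:step}
There are absolute constants $M,R,C_1\ge1$ and $c_1>0$ with the following property. For every $R$-admissible triple and every starting point $z_0\in\Omega$, there are a stopping time $T\le T_\Omega$ and a random variable $\xi$ such that $|\xi|\le C_1$, $\E\xi\ge c_1$, and
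\begin{gather*}
 Z(z_T)\ge C_1^{-1}Z(z_0),\qquad J(z_T)\le C_1J(z_0),\\
 Z(z_T)\ge e^{\xi}Z(z_0)\quad\text{on the event }\{T<T_\Omega\}.
\end{gather*}
\end{proposition}

The proof has two cases, according to which term in \eqref{eq:Z} is larger.

\subsection{Differential inequalities}
Write $v(\zeta):=\im\zeta\,\|F'(\zeta)\|$. For $z=t+ih\in\overline\Omega$, conditions (ii), (iii) and Cauchy's estimates give
\begin{equation}\label{eq:v}
 v(t'+ia)\lesssim(a/h)^{5/6}U(z)^{1/2}\qquad\text{if }h\le a\le B,\ |t'-t|\le a .
\end{equation}
Define
\[
 v^*(z):=\sup_{h\le a\le B}\frac ha\,v(t+ia),\qquad \cE:=U^{1/2}v^*+U/R .
\]

\begin{lemma}\label{lem:differential}
At points of $\overline\Omega$ with $h\le b$, one has $\|g_b\|\le J$, $U^{1/2}\lesssim J$, and
\begin{equation}\label{eq:differential}
 |\cL J|\lesssim U^{1/2},\qquad h|\bar\partial H_b|\lesssim U,\qquad
 \bigl|\cL H_b-\tfrac i2U\bigr|\lesssim\cE .
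\end{equation}
Moreover, let $\varepsilon>0$ and let $R$ be large in terms of $\varepsilon$. If $T\le T_\Omega$ is a stopping time and $U(z_s)\le m$ for $s\le T$, then
\begin{equation}\label{eq:error}
 \E\int_0^T\cE(z_s)\,ds\le\varepsilon\,\E\int_0^TU(z_s)\,ds+C_\varepsilon m .
\end{equation}
\end{lemma}
\begin{proof}
The first two bounds follow from the definitions and (ii). By Cauchy's estimates, the derivatives of $U^{1/2}$ of order $j\le2$ at $t+ia$ are $O(a^{-j}U(t+ia)^{1/2})$. Together with (iii), this bounds $\cL J$.

We have $h\partial_hg_b=-u$, and $h\|\partial_tg_b\|\lesssim U^{1/2}$ by \eqref{eq:v}. This bounds $\bar\partial H_b=\ip{F}{\bar\partial g_b}$. Since $u$ is harmonic, integration by parts gives
\[
 \cL g_b=u(z)-\frac{h^2}b\,(\partial_hu)(t+ib)-h^2\int_h^b(\partial_hu)(t+ia)\,\frac{da}{a^2}.
\]
Thus $\|\cL g_b-u\|\le2v^*$. The last estimate in \eqref{eq:differential} now follows from (i) and the identities
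\[
 \cL H_b=\ip{F}{\cL g_b}+4h^2\ip{F'}{\bar\partial g_b},\qquad
 \ip{F}{u}=\tfrac i2\bigl(U-\ip FF\bigr).
\]

For \eqref{eq:error}, fix $1\le r\le R-1$, and let a tilde denote the average, with respect to hyperbolic area, over the hyperbolic disk of radius $r+1$. Use \eqref{eq:v} for $a\ge e^rh$, and the sub-mean value property of $\|F'\|^2$ for $a\le e^rh$. This gives
\[
 (v^*)^2\le Ce^{-r/3}U+C_r\widetilde{v^2}.
\]
The operator $\cL$ commutes with hyperbolic averaging, so $\cL\widetilde U=4\widetilde{v^2}$. Also $\widetilde U\lesssim_rU$ by (ii). Dynkin's formula therefore gives $\E\int_0^T\widetilde{v^2}\,ds\lesssim_rm$. Finally, use $U^{1/2}v^*\le\frac\varepsilon4U+\varepsilon^{-1}(v^*)^2$ and take $r$ large in terms of $\varepsilon$.
\end{proof}

\subsection{The case of a large correlation}
\begin{proof}[Proof of Proposition~\ref{prop:step} when $Z(z_0)>MU(z_0)$]
Write $z_0=t_0+ih_0$, and let $b$ be the largest height with $Z(z_0)=|H_b(z_0)|$. Multiplying $F$ by a positive constant, we may assume $Z(z_0)=1$. Define
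\[
 \Psi(z):=\ip{F(z)}{g_b(z_0)},\qquad H^{(1)}:=H_b,\qquad H^{(2)}:=H_b-\Psi,\qquad S:=\frac{H_b}\Psi .
\]
Then $\Psi$ is holomorphic, $|\Psi(z_0)|=1$, and $S(z_0)=1$. We will see that $H^{(1)}$ and $H^{(2)}$ are essentially confined to the upper half-plane. This prevents $\Psi$ from winding many times while $S$ stays bounded.

Fix an absolute constant $\rho$ such that the diffusion leaves the box
\[
 \mathcal B:=\{t+ih:|t-t_0|<\rho h_0,\ 0<h<\rho h_0\}
\]
with probability at most $1/10$. By (iii), $M<|H_b(z_0)|/U(z_0)\lesssim(b/h_0)^{5/6}$. So $b>\rho h_0$ if $M$ is large.

For constants $A$ and $A'$ to be chosen, let $T$ be the first time at which one of the following occurs:
\begin{enumerate}[(a)]
 \item $|S|=100$, or $MU=100|\Psi|$, or the path leaves $\Omega$;
 \item $\bigl|\log|\Psi|\bigr|=A$;
 \item $J=A'J(z_0)$;
 \item the path leaves $\mathcal B$.
\end{enumerate}
Up to time $T$ we have $U\le m:=100e^A/M$. Below, $o(1)$ denotes a quantity that tends to zero as $M,R\to\infty$ with $A$ fixed, uniformly in everything else. Integrals without limits are taken along the path over $[0,T]$.

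\smallskip\noindent\emph{Two half-plane constraints.}
For $z=t+ih$ in the closed box, $g_b(z)=g_{\rho h_0}(z)+g_b(t+i\rho h_0)$. By (iii) and \eqref{eq:v} at $z_0$,
\[
 \|g_b(t+i\rho h_0)-g_b(z_0)\|\lesssim U(z_0)^{1/2}.
\]
Hence $H^{(2)}=H_{\rho h_0}+O(m)$ up to time $T$. Now use (iv) and $H^{(1)}-H^{(2)}=\Psi$. If $M$ is large in terms of $A$, then up to time $T$,
\begin{equation}\label{eq:constraints}
 \im H^{(j)}\ge-Cm\ge-\tfrac13|\Psi|\quad(j=1,2),\qquad Z\ge\tfrac13|\Psi| .
\end{equation}

\smallskip\noindent\emph{The error terms.}
Since $|H_b|\le100e^A$, Dynkin's formula and \eqref{eq:differential} give $\E\int U\lesssim e^A+\E\int\cE$. By \eqref{eq:error}, it follows that
\begin{equation}\label{eq:local-time}
 \E\int U\lesssim e^A,\qquad\E\int\cE=o(1).
\end{equation}
Put $w=h|\Psi'/\Psi|$. Since $\cL(\log|\Psi|)^2=2w^2$, we have $\E\int w^2\le A^2$. Therefore
\[
 \E\int wU\le A\Bigl(m\,\E\int U\Bigr)^{1/2}=o(1).
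\]
As $\cL S=\cL H_b/\Psi-4h^2\Psi'\,\bar\partial H_b/\Psi^2$, we conclude that
\begin{equation}\label{eq:LS}
 \E\int\Bigl|\cL S-\frac{iU}{2\Psi}\Bigr|=o(1).
\end{equation}

\smallskip\noindent\emph{Alternative (b) is unlikely.}
Apply Dynkin's formula to $|S|^2+|S-1|^2$, which is at most $2\cdot101^2$. By \eqref{eq:LS},
\[
 \E\int\Bigl(4h^2|\nabla S|^2+\frac{U\,(\im H^{(1)}+\im H^{(2)})}{|\Psi|^2}\Bigr)\le2\cdot101^2+o(1).
\]
By \eqref{eq:constraints}, $|\im\Psi|\le\im H^{(1)}+\im H^{(2)}+O(m)$. Also $\re(iU/2\Psi)=U\im\Psi/2|\Psi|^2$. Together with \eqref{eq:local-time} and \eqref{eq:LS}, this gives
\[
 \E\int h^2|\nabla S|^2+\E\int|\cL\re S|\le C+o(1),
\]
where $C$ does not depend on $A$. Thus $\re S$ is the sum of a martingale with expected quadratic variation $O(1)$ and a process with expected total variation $O(1)$. During each crossing of $[1/3,2/3]$ by $\re S$, one of these two parts changes by at least $1/6$. So the expected number of crossings is $O(1)$. Choose an absolute constant $n_0$ such that $n_0$ or more crossings occur with probability at most $1/10$.

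By \eqref{eq:constraints}, $\re S\ge2/3$ whenever $\Psi$ is on the positive imaginary axis, and $\re S\le1/3$ whenever it is on the negative imaginary axis. Each passage of $\Psi$ between these rays therefore forces a crossing. The process $\log\Psi(z_s)$ is a time-changed planar Brownian motion. Fix an absolute constant $A$ so large that, with probability at least $9/10$, the exponential of such a Brownian motion makes $n_0$ passages before its real part changes by $A$. Then alternative (b) has probability at most $2/10$.

\smallskip\noindent\emph{Alternative (c) is unlikely.}
We have $e^{-A}\le|\Psi|\le U^{1/2}J(z_0)$, so $U^{1/2}\le e^AJ(z_0)U$. By \eqref{eq:differential} and \eqref{eq:local-time}, $\E J(z_T)\lesssim e^{2A}J(z_0)$. For a large absolute constant $A'$, alternative (c) has probability at most $1/10$.

\smallskip\noindent\emph{Conclusion.}
Alternative (a) has probability at least $1/2$. Put $\xi=\log(100|\Psi(z_T)|)$ on that event, and $\xi=\log(|\Psi(z_T)|/3)$ otherwise. Since $\E\log|\Psi(z_T)|=0$, we have $\E\xi\ge\frac12\log(100/3)$. The other assertions follow from \eqref{eq:constraints} and the definition of $T$. We now fix $M$. The argument applies for every sufficiently large $R$.
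\end{proof}

\subsection{The case of small correlations}
\begin{lemma}\label{lem:scalar}
Given $M$, there is $R_0$ such that no holomorphic function $\phi$ on the disk $\mathcal D=\{z:d(z,z_0)<R_0\}$ satisfies $\phi(z_0)=1$ together with
\[
 |\phi(z')|\le2e^{4d(z,z')}|\phi(z)|,\qquad
 \Bigl|\int_h^b\phi(t+ia)\,\frac{da}a\Bigr|\le5M|\phi(z)|
\]
whenever $z=t+ih$, $z'$ and $t+ib$ lie in $\mathcal D$ and $b\ge h$.
\end{lemma}
\begin{proof}
We may take $z_0=i$. If the lemma fails, a normal families argument gives such a function on all of $\HH$. The first condition implies $h|\phi'/\phi|\lesssim1$. Hence, for a small absolute $\eta>0$ and all $|t|\le1$, $h<1$,
\[
 1\lesssim\Bigl|\int_1^{1+\eta}\phi(t+ia)\,\frac{da}a\Bigr|\le10M|\phi(t+ih)| .
\]
So $1/\phi$ is bounded on this rectangle. By the theorems of Fatou and Riesz, it has a nonzero vertical limit at some $t\in(-1,1)$. At that $t$, the integral $\int_h^1\phi(t+ia)\,da/a$ is unbounded as $h\to0$, while $\phi(t+ih)$ is bounded. This contradicts the second condition.
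\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step} when $Z(z_0)=MU(z_0)$]
Normalize $U(z_0)=1$ and put $\phi(z)=\ip{F(z)}{\overline{F(z_0)}}$. Then $\phi(z_0)=1$ and
\[
 \|F-\phi F(z_0)\|^2=U-|\phi|^2 .
\]
Take $R_0$ and $\mathcal D$ from Lemma~\ref{lem:scalar}, and let $\eta>0$ be small. We claim that some $z=t+ih\in\mathcal D$ satisfies
\begin{equation}\label{eq:gain-point}
 U(z)>(1+2\eta)|\phi(z)|^2\qquad\text{or}\qquad|H_b(z)|>2M|\phi(z)|^2
\end{equation}
for some $b\ge h$ with $t+ib\in\mathcal D$.

Suppose not. Then (ii) gives the first condition of Lemma~\ref{lem:scalar}. Replacing $F$ by $\phi F(z_0)$ and using (i), we also get
\[
 H_b(z)=\frac i2\,\phi(z)\int_h^b\overline{\phi(t+ia)}\,\frac{da}a+O_{R_0}(\eta^{1/2}+R^{-1}).
\]
Since $|\phi|\asymp_{R_0}1$, this gives the second condition when $\eta$ is small and $R$ is large in terms of $R_0$. This contradiction proves the claim. We fix such an $\eta$.

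On the disk of radius $R_0+1$ we have $U\asymp1$. By Cauchy's estimates, the functions in \eqref{eq:gain-point} have bounded hyperbolic gradients there. So the closed set
\[
 \Gamma:=\{z:Z(z)\ge(1+\eta)M|\phi(z)|^2\}
\]
contains a hyperbolic disk of radius $\gtrsim1$ centred in $\mathcal D$.

Let $T'$ be the first time at which the path hits $\Gamma$ or reaches distance $R_0+1$ from $z_0$. It hits $\Gamma$ first with probability $\gtrsim1$. Up to time $T'$ we have $U/2\le|\phi|^2\le U$, so $\log|\phi|$ is a bounded martingale. Put
\[
 T=\min\{T',T_\Omega\},\qquad \xi=2\log|\phi(z_{T'})|+\one_\Gamma(z_{T'})\log(1+\eta).
\]
Then $\xi$ is bounded, $\E\xi\gtrsim1$, and $Z(z_{T'})\ge e^\xi Z(z_0)$. The bounds $Z(z_T)\gtrsim Z(z_0)$ and $J(z_T)\lesssim J(z_0)$ follow from (ii).
\end{proof}

\subsection{Iteration}
\begin{proof}[Proof of Theorem~\ref{thm:harmonic}]
Choose $\beta$ so small that $|\xi|\le C_1$ and $\E\xi\ge c_1$ imply $\E e^{-\beta\xi}\le1-\beta c_1/2$. Then choose $\kappa$ so small that
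\[
 \lambda:=C_1^{\beta\kappa}(1-\beta c_1/2)<1 .
\]
Put $W=ZJ^{-\kappa}$. Start at $i$ and apply Proposition~\ref{prop:step} repeatedly, obtaining stopping times $0=T_0\le T_1\le\dots\le T_\Omega$. By the strong Markov property, the variables
\[
 X_j:=W(z_{T_j})^{-\beta}\one_{\{T_j<T_\Omega\}}
\]
satisfy $\E[X_{j+1}\mid\mathcal F_{T_j}]\le\lambda X_j$. Since $W$ is bounded on $\overline\Omega$, almost surely $T_j=T_\Omega$ for some $j$.

The last step decreases $W$ by at most a factor $C_1^2$. The maximal inequality for nonnegative supermartingales therefore gives
\[
 \Prob\bigl(W(z_{T_\Omega})\le W(i)/D\bigr)
 \le\Prob\bigl(\sup_jX_j\ge(D/C_1^2)^\beta X_0\bigr)\lesssim D^{-\beta}
\]
for every $D>0$. Finally, $W(i)\ge U(i)J(i)^{-\kappa}$, and $W\lesssim U^{1/2}J^{1-\kappa}$ by Lemma~\ref{lem:differential}.
\end{proof}

\section{Measures with many bounded projections}\label{sec:measures}
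Let $L$ be a large integer. In this section, $\nu\ne0$ is a positive measure on $B(0,2)$ such that
\begin{equation}\label{eq:block-measure}
 \nu\text{ has density at most }2^L,\qquad\nu(B(p,r))\le3r\quad\text{for all disks}.
\end{equation}
Summing \eqref{eq:one-scale} over dyadic scales, we obtain
\begin{equation}\label{eq:trivial}
 c^2(\nu)\lesssim L\|\nu\|,\qquad
 c^2(\nu)-c^2(\nu')\lesssim L\|\nu-\nu'\|\quad\text{if }0\le\nu'\le\nu .
\end{equation}
We improve the first bound when most of $\nu$ has bounded projections in a set of directions that is not too small.

\begin{theorem}\label{thm:block}
There is an absolute constant $c_2\in(0,1/2)$ with the following property. Let $G\subset[-1,1]$ be measurable, with $|G|\ge L^{-c_2}$. Suppose there is a measurable family of measures $0\le\nu_t\le\nu$, for $t\in G$, such that
\[
 P_t\nu_t\le2,\qquad\|\nu-\nu_t\|\le L^{-100}\|\nu\| .
\]
Then $c^2(\nu)\lesssim L^{1-c_2}\|\nu\|$.
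\end{theorem}

Let $f_t$ be the function \eqref{eq:f} for $\nu_t$, and put
\[
 U_t(z):=\frac1{\|\nu\|}\int|f_t(z)|^2\,d\nu_t=\frac1{6\|\nu\|}\iiint c_z^2\,d\nu_t\,d\nu_t\,d\nu_t .
\]

\subsection{Decay above a good direction}
\begin{lemma}\label{lem:decay}
For every $t\in G$,
\[
 \int_{e^{-L}}^{e^L}U_t(t+ia)\,\frac{da}a\lesssim L .
\]
\end{lemma}
\begin{proof}
For a triple, let $s$ and $s'$ be the largest and smallest of the numbers $|P_t(e_j)|$, and let $X=\max|x_j|$. The image triangle under $P_{t+ia}$ has diameter at least $\max\{s,aX\}$. Each of its sides makes an angle at most $aX/s'$ with the real axis. By the law of sines,
\[
 c_{t+ia}\lesssim\min\Bigl\{\frac{aX}{s's},\frac1s,\frac1{aX}\Bigr\},
 \qquad\text{so}\qquad
 \int_0^\infty c_{t+ia}^2\,\frac{da}a\lesssim\frac{1+\log(s/s')}{s^2}.
\]
Since $P_t\nu_t\le2$, the last expression has integral $O(\|\nu\|)$ over the triples with $s$ in any one dyadic interval. There are $O(L)$ such intervals with $e^{-2L}\le s\lesssim1$.

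Now fix $a\ge e^{-L}$ and consider the triples with $s<e^{-2L}$. For each $p$, the set of $q$ with $|P_t(p-q)|<e^{-2L}$ and $|P_{t+ia}(p-q)|\le\rho$ has $\nu_t$-measure $O(\min\{e^{2L}\rho^2,e^{-2L}\})$. Summing over dyadic $\rho$ as in \eqref{eq:one-scale}, we see that these triples contribute $O(1)$ to $U_t(t+ia)$.
\end{proof}

\subsection{One holomorphic function for all directions}
We cannot use the function \eqref{eq:f} for $\nu$ itself, since the small measure $\nu-\nu_t$ may dominate its norm near $t$. We truncate it holomorphically.

Write $f=f^++f^-$, where $f^\pm$ is the part of the integral \eqref{eq:f} on which the first coordinate of $p-q$ has sign $\pm$. Split $f_t$ in the same way. On $\HH$ we have $\re(\pm if^\pm)\ge0$. Put
\[
 F_0:=\frac{f^+}{1+iL^{-20}f^+}+\frac{f^-}{1-iL^{-20}f^-},\qquad F:=F_0\oplus(1,i).
\]
Then $F$ is a bounded holomorphic function on $\HH$ with values in $L^2(\nu/\|\nu\|)\oplus\C^2$. We use the notation of Section~\ref{sec:brownian} for it.

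\begin{lemma}\label{lem:comparison}
Let $t\in G$, and let $\zeta,\zeta'$ lie in
\[
 V_t:=\{\zeta:|\re\zeta-t|\le L\im\zeta,\ \im\zeta\ge e^{-2L}\}.
\]
Then $\ip{F(\zeta)}{F(\zeta)}=O(L^{-14})$, $U(\zeta)=2+U_t(\zeta)+O(L^{-14})$, and
\[
 \ip{u(\zeta)}{u(\zeta')}=1+\frac1{\|\nu\|}\int\im f_t(\zeta)\,\im f_t(\zeta')\,d\nu_t+O(L^{-14}).
\]
\end{lemma}
\begin{proof}
For $\zeta\in V_t$ we have $|P_t|\lesssim L|P_\zeta|$. Hence, for every $p$,
\[
 \nu_t\{q:|P_\zeta(p-q)|\le\rho\}\lesssim\min\{e^{3L}\rho^2,L\rho,1\},
 \qquad\int\frac{d\nu_t(q)}{|P_\zeta(p-q)|}\lesssim L^2 .
\]
Thus $|f_t^\pm(\zeta)|\lesssim L^2$ everywhere, and Fubini's theorem gives
\[
 \int|f^\pm(\zeta)-f_t^\pm(\zeta)|\,d\nu_t\lesssim L^{-98}\|\nu\| .
\]
On the half-plane $\re(\pm iw)\ge0$, the map $w\mapsto w/(1\pm iL^{-20}w)$ is $1$-Lipschitz, is bounded by $L^{20}$, and differs from $w$ by at most $L^{-20}|w|^2$. Therefore
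\[
 |F_0-f_t|\lesssim L^{-16}+\sum_\pm\min\{L^{20},|f^\pm-f_t^\pm|\}.
\]
Integrating the square against $\nu_t$ and $\nu-\nu_t$ separately gives $\|F_0(\zeta)-f_t(\zeta)\|\lesssim L^{-16}$ in $L^2(\nu/\|\nu\|)$. Since $|f_t|\lesssim L^2$, replacing $F_0$ by $f_t$ and $\nu$ by $\nu_t$ changes each inner product by $O(L^{-14})$. The first assertion also uses \eqref{eq:isotropy} for $\nu_t$.
\end{proof}

\subsection{The curvature bound}
\begin{proof}[Proof of Theorem~\ref{thm:block}]
By \eqref{eq:trivial}, we may assume that $L$ is large. By Lemma~\ref{lem:decay}, Fubini's theorem and Chebyshev's inequality, there are a height $h_0\in[e^{-L},e^{-L/2}]$ and a set $G'\subset G$ such that $|G'|\ge|G|/2$ and
\begin{equation}\label{eq:bottom}
 U_t(t+ih_0)\lesssim1\qquad\text{for }t\in G'.
\end{equation}
Let $\omega$ be the Poisson integral of $\one_{G'}$. Put $A=2/\omega(i)$, so that $2\le A\lesssim L^{c_2}$, and define
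\[
 \Omega:=\{z\in\HH:\omega(z)>1/A,\ \im z>h_0\}.
\]
Every $z\in\overline\Omega$ satisfies $|z|\lesssim A$, and there is $t(z)\in G'$ with $|\re z-t(z)|\le A\im z$. Take $R$ from Theorem~\ref{thm:harmonic} and set $B=e^R\sup_\Omega\im z\lesssim A$.

The hyperbolic $R$-neighbourhood of the vertical segment from $z$ to height $B$ lies in $V_{t(z)}$. Apply Lemma~\ref{lem:basic} and Proposition~\ref{prop:positivity} to $\nu_{t(z)}$, and transfer the conclusions to $F$ by Lemma~\ref{lem:comparison}. Since $U\ge2$ and $\log(B/h_0)\lesssim L$, the errors are absorbed, and $(F,\Omega,B)$ is $R$-admissible.

The bottom edge $\partial\Omega\cap\{\im z=h_0\}$ has harmonic measure at least $1/A$ at $i$. Indeed, $\omega(i)=2/A$, while $\omega\le1$ on that edge and $\omega=1/A$ on the rest of the boundary. Theorem~\ref{thm:harmonic}, with $D=(CA)^{1/\beta}$, therefore gives a point $z$ on the bottom edge such that
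\begin{equation}\label{eq:final-point}
 U(i)J(i)^{-\kappa}\lesssim A^{1/\beta}U(z)^{1/2}J(z)^{1-\kappa}.
\end{equation}

Put $t=t(z)$. For $a\ge h_0$, formula \eqref{eq:cz} gives $U_t(\re z+ia)\lesssim A^6U_t(t+ia)$. So $U(z)\lesssim A^6$ by \eqref{eq:bottom}, and $J(z)\lesssim A^3L$ by Lemma~\ref{lem:decay} and the Cauchy--Schwarz inequality. By (iii), $J(i)\lesssim A\,U(i)^{1/2}$. Substitution in \eqref{eq:final-point} yields
\[
 U(i)^{1-\kappa/2}\lesssim A^{7+1/\beta}L^{1-\kappa},
 \qquad\text{so}\qquad U(i)\lesssim A^{14+2/\beta}L^{1-\kappa/2}.
\]
The map $P_i$ is an isometry. Hence \eqref{eq:trivial} and Lemma~\ref{lem:comparison} give $c^2(\nu)\lesssim U(i)\|\nu\|$. It remains to choose $c_2$ with $(15+2/\beta)c_2\le\kappa/2$.
\end{proof}

\section{Measures that depend on the direction}\label{sec:blocks}
\begin{theorem}\label{thm:curvature}
Let $(\mu_t)_{|t|\le1}$ be a measurable family of positive measures on a bounded set, with $P_t\mu_t\le1$. Suppose that $\mu:=\frac12\int_{-1}^1\mu_t\,dt$ has mass one and density at most $2/\delta$. Then
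\[
 c^2(\mu)\lesssim N^{1-2c},\qquad N:=\log(2+1/\delta),\qquad c:=c_2/410 .
\]
\end{theorem}

The hypothesis implies $\mu(B(p,r))\le3r$. By \eqref{eq:one-scale}, each dyadic range of diameters contributes $O(1)$ to $c^2(\mu)$, and all diameters outside $[\delta,1]$ together contribute $O(1)$. We may therefore assume that $N$ is large. Put $L=\lceil N^{1/205}\rceil$.

\subsection{Decomposition into blocks}
Let $\varphi_r$ be normalized area measure on $B(0,r)$. Given a translate of the dyadic grid, let $\mathcal Q$ be the family of its squares $Q$ with $\mu(Q)>0$ and side length $\ell(Q)\in[\delta,2^L]$. Then
\begin{equation}\label{eq:total-mass}
 \sum_{Q\in\mathcal Q}\mu(Q)\lesssim N .
\end{equation}
For $Q\in\mathcal Q$, define
\[
 \mu^Q:=(\one_Q\mu)*\varphi_{2^{-L}\ell(Q)},\qquad
 \mu_t^Q:=(\one_Q\mu_t)*\varphi_{2^{-L}\ell(Q)},\qquad
 a_t^Q:=\frac{\mu_t(Q)}{\mu(Q)} .
\]
After translating, and dividing both lengths and masses by $\ell(Q)$, the measure $\mu^Q$ satisfies \eqref{eq:block-measure}. This rescaling preserves the ratio of curvature to mass, and it preserves bounds on projected densities.

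\begin{lemma}\label{lem:decomposition}
For some translate of the grid,
\[
 c^2(\mu)\lesssim1+\frac1L\sum_{Q\in\mathcal Q}c^2(\mu^Q).
\]
\end{lemma}
\begin{proof}
Consider the triples of diameter $\rho\in[\delta,1]$. By linear growth, those with a side shorter than $2^{-L/10}\rho$ contribute $O(N2^{-L/10})=O(1)$.

For any other triple, there are $\gtrsim L$ dyadic lengths $\ell\in[2^{L/4}\rho,2^{L/2}\rho]$. For each of them, the triple lies in a single square of side $\ell$ with probability at least $1/2$ when the grid is translated at random. Moving the points by at most $2^{-L}\ell$ changes the angles of the triangle by $O(2^{-2L/5})$. By the law of sines, it changes the curvature by $O(2^{-2L/5}/\rho)$. The square of this error has total integral $O(N2^{-4L/5})=O(1)$. Average over the displacements and the translation, and integrate over the triples.
\end{proof}

\subsection{Most blocks hardly depend on the direction}
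Fix the grid from Lemma~\ref{lem:decomposition}. Call $Q\in\mathcal Q$ \emph{light} if $\mu(Q)\le2^{-2L}\ell(Q)$, and \emph{uniform} if
\begin{equation}\label{eq:uniform}
 \frac12\int_{-1}^1\|\mu_t^Q-a_t^Q\mu^Q\|\,dt\le2L^{-101}\mu(Q).
\end{equation}

\begin{lemma}\label{lem:entropy}
The squares that are neither light nor uniform satisfy $\sum\mu(Q)\lesssim L^{204}$.
\end{lemma}
\begin{proof}
Work with the probability measure $d\mu(p)\,dt/2$. Let $w_k(p,t)=\mu_t(Q)/\mu(Q)$, where $Q$ is the square of side $2^{-k}$ containing $p$. This is a martingale in $k$, and its average over $t$ is one.

Define the convex function $\Phi$ by $\Phi(1)=\Phi'(1)=0$ and $\Phi''(w)=w^{-1}\one_{\{w\le2^{3L}\}}$. Then $0\le\Phi(w)\le1+3Lw$. So $\E\Phi(w_k)$ is nondecreasing in $k$ and is $O(L)$. For $0<w\le2^{3L-1}$ and $w'\ge0$,
\[
 \Phi(w')-\Phi(w)-\Phi'(w)(w'-w)\gtrsim\frac{(w'-w)^2}{w+w'} .
\]
On a square of side $2^{-k}$ that is not light, $w_k\le2^{2L+1}$, because $\mu_t(Q)\le2\ell(Q)$. Let $\varepsilon_Q$ be the average of $|w_{k+2L}-w_k|$ over $Q\times[-1,1]$. The Cauchy--Schwarz inequality and telescoping give
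\[
 \sum_{Q\text{ not light}}\varepsilon_Q^2\,\mu(Q)
 \lesssim\sum_k\bigl(\E\Phi(w_{k+2L})-\E\Phi(w_k)\bigr)\lesssim L^2 .
\]

Move the mass in each subsquare of side $2^{-2L}\ell(Q)$ to its centre. This changes $\mu^Q$ and $\mu_t^Q$ in total variation by $O(2^{-L})$ times their masses. Hence the left side of \eqref{eq:uniform} is at most $(\varepsilon_Q+O(2^{-L}))\mu(Q)$. A square that is not uniform therefore has $\varepsilon_Q>L^{-101}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curvature}]
If $Q$ is light, then \eqref{eq:one-scale} gives $c^2(\mu^Q)\lesssim\mu(Q)$.

Suppose that $Q$ is uniform, and write $a_t=a_t^Q$. Let $G$ be the set of $t\in[-1,1]$ such that
\[
 a_t\ge\tfrac12,\qquad\|\mu_t^Q-a_t\mu^Q\|\le L^{-100}a_t\,\mu(Q).
\]
Since $a_t$ has average one, \eqref{eq:uniform} gives $\int_Ga_t\,dt\ge1/2$. For $t\in G$, the measure $\nu_t:=\min\{\mu^Q,\mu_t^Q/a_t\}$ satisfies
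\[
 P_t\nu_t\le1/a_t\le2,\qquad\|\mu^Q-\nu_t\|\le L^{-100}\mu(Q).
\]
If $|G|\ge L^{-c_2}$, Theorem~\ref{thm:block} gives
\begin{equation}\label{eq:good-block}
 c^2(\mu^Q)\lesssim L^{1-c_2}\mu(Q).
\end{equation}
Otherwise $a_t\ge L^{c_2}/2$ for some $t\in G$. Then $\nu_t(B(p,r))\lesssim L^{-c_2}r$, so $c^2(\nu_t)\lesssim L^{1-2c_2}\mu(Q)$ by \eqref{eq:one-scale}. In view of \eqref{eq:trivial}, the bound \eqref{eq:good-block} holds in this case too.

For the remaining squares, use \eqref{eq:trivial} and Lemma~\ref{lem:entropy}. Lemma~\ref{lem:decomposition} and \eqref{eq:total-mass} now give
\[
 c^2(\mu)\lesssim NL^{-c_2}+L^{204}\lesssim N^{1-c_2/205}.\qedhere
\]
\end{proof}

\section{Proofs of the main results and the remaining gap}\label{sec:conclusions}
\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume $K\ne\varnothing$ and put $E'=\Nbd{\delta/2}{K}$. Each component of a projection of $E'$ has length at least $\delta$, so $\Fav(E)\le2\Fav(E')$. After a rotation,
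\[
 m:=\frac12\int_{-1}^1|P_t(E')|\,dt\asymp\Fav(E).
\]
Inequality \eqref{eq:main} is invariant under dilations, so we may take $m=1$.

Let $\lambda_t$ be the density of the image under $P_t$ of area measure on $E'$. It is positive almost everywhere on $P_t(E')$. The measure with density $\one_{E'}/(\lambda_t\circ P_t)$ therefore projects to Lebesgue measure on $P_t(E')$. Let $\mu_t$ be its convolution with $\varphi_{\delta/2}$. Then $\mu_t$ is supported on $E$, has mass $|P_t(E')|$ and density at most $2/\delta$, and satisfies $P_t\mu_t\le1$.

By Theorem~\ref{thm:curvature}, the average $\mu$ has $c^2(\mu)\lesssim N^{1-2c}$. A small constant multiple of $N^{c-1/2}\mu$ thus satisfies the hypotheses of Theorem~\ref{thm:Melnikov}. Hence $\gamma(E)\gtrsim N^{c-1/2}$. Since $N\asymp\log(2+\Fav(E)/\delta)$, this is \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:disks}]
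Put $\delta=\Fav(E)/4n$. The disks of radius less than $\delta$ have total Favard length at most $\Fav(E)/2$. The union of the other disks is the $\delta$-neighbourhood of a compact set, and its Favard length is between $\Fav(E)/2$ and $4n\delta$. Apply Theorem~\ref{thm:main} to it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:level}]
By homogeneity and dilation, we may take $\lambda=\sum|a_j|=1$. Let $\phi(p)=\sum a_j/(p-p_j)$. We use Tolsa's weak-type estimate \cite{Tol02,Tol03}: a compact set, disjoint from the support of a complex measure $\sigma$, on which the Cauchy transform of $\sigma$ has modulus at least $s$ has analytic capacity $O(\|\sigma\|/s)$.

The disks $B(p_j,1/n)$ have total Favard length at most $2$. Let $K$ be the set of points at distance at least $1/n$ from every $p_j$ at which $|\phi|\ge1$. Put $\delta=1/(8n^2)$ and $E=\Nbd{\delta}{K}$. On $E$ we have $|\phi'|\le4n^2$, and hence $|\phi|\ge1/2$. So $\gamma(E)\lesssim1$. Also $K\subset\bigcup_jB(p_j,1)$, so $\Fav(E)/\delta\lesssim n^3$. Theorem~\ref{thm:main} completes the proof.
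\end{proof}

\subsection{The remaining gap}
We have not proved \eqref{eq:qualitative} or \eqref{eq:quantitative}. The constant $c$ is small, and we have not computed it. The next proposition, whose proof uses Stein's method of random translates \cite{Ste}, shows that even the qualitative conjecture requires removing the logarithm from \eqref{eq:main} entirely.

\begin{proposition}\label{prop:equivalence}
If \eqref{eq:qualitative} holds for all compact sets, then so does \eqref{eq:quantitative}.
\end{proposition}
\begin{proof}
Suppose that \eqref{eq:quantitative} fails. Give the space of lines its invariant measure. We claim that, for every nonempty bounded open set $O$ and every $\varepsilon>0$, there is a compact set $E\subset O$ with $\gamma(E)<\varepsilon$ which meets all the lines meeting $O$, except for a set of measure less than $\varepsilon$.

Choose a finite union of closed disks $O'\subset O$ which meets all those lines except for a set of measure $\varepsilon/2$. Let $\lambda(\ell)$ be the length of $\ell\cap O'$ divided by the area of $O'$. Choose $s$ so large that the integral of $e^{-s\lambda(\ell)}$ over the lines meeting $O'$ is less than $\varepsilon/2$. Take a compact set $K$ with $\Fav(K)=1$ and $\gamma(K)$ very small.

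Let $E$ be the union of $n$ independent copies of $(s/n)K$, each rotated uniformly and translated by a uniform point of $O'$. For large $n$ we have $E\subset O$. The semiadditivity of analytic capacity \cite{Tol03} gives $\gamma(E)\lesssim s\gamma(K)$, which we may make less than $\varepsilon$. Each copy meets a fixed line $\ell$ with probability $s\lambda(\ell)/n+o(1/n)$. So $E$ misses $\ell$ with probability tending to $e^{-s\lambda(\ell)}$, and the claim follows by dominated convergence.

Start with the open unit disk $O_0$, and apply the claim repeatedly with $\varepsilon_j=10^{-j}$. Outer regularity of $\gamma$ gives open sets $O_j$ such that $\overline{O_j}\subset O_{j-1}$ and $\gamma(\overline{O_j})<\varepsilon_j$, while the lines meeting every $O_j$ have positive measure. Then $\bigcap_j\overline{O_j}$ has positive Favard length and zero analytic capacity.
\end{proof}

Two steps of our argument limit the exponent. The constants $\kappa$ and $\beta$ in Theorem~\ref{thm:harmonic} are small, and Section~\ref{sec:blocks} removes the dependence on the direction only on blocks whose length is a small power of the number of scales. The following problem lies between Theorem~\ref{thm:main} and the conjecture.

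\begin{question}
Is it true, for every $\varepsilon>0$, that each union $E$ of $n$ disks satisfies
\[
 \Fav(E)\lesssim_\varepsilon(\log2n)^\varepsilon\,\gamma(E)?
\]
\end{question}

\end{document}
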